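\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Mhat}{\widehat{\mathcal M}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Aut}{\mathrm{Aut}}

\title[Growth of the cohomology of moduli space]{Admissible fat graphs and the growth of the cohomology of moduli space}
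\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harer and Zagier showed that the total Betti number of the moduli space $\cM_g$ grows super-exponentially with the genus. Chan, Galatius and Payne showed that $H^{4g-6}(\cM_g;\Q)$ grows at least exponentially. We prove that it grows at most exponentially, and more generally that $\dim H^{4g-5-k}(\cM_g;\Q)\leq 2e^k(k+1)^{2g}$ for all $k\geq0$. We then show that there is a constant $c>0$ such that all but an exponentially small proportion of the rational cohomology of $\cM_g$ lies in degrees between $(2+c)g$ and $(4-c)g$. Both results rest on a small free resolution of the Steinberg module of the mapping class group, which we obtain by filtering a complex of admissible fat graphs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\cM_g$ be the moduli space of closed Riemann surfaces of genus $g\geq2$. Its rational cohomology is known in degrees up to about $2g/3$ by the theorem of Madsen and Weiss \cite{MW}, and it vanishes above degree $4g-5$ by a theorem of Harer \cite{Har}. In between it is very large. Harer and Zagier prove in \cite{HZ} that the Euler characteristic of $\cM_g$ is asymptotic to $B_{2g}/4g(g-1)$, where $B_{2g}$ is a Bernoulli number. Since $|B_{2g}|\sim2(2g)!/(2\pi)^{2g}$ and $\pi e<9$, this gives
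\begin{equation}\label{HZ}
\sum_i\dim H^i(\cM_g;\Q)\geq(g/9)^{2g}\qquad\text{for all large }g.
\end{equation}

An Euler characteristic does not say how large any given Betti number is, or which degrees are responsible for \eqref{HZ}. In this paper we settle whether super-exponential growth can occur at a fixed distance from the top degree $4g-5$. It cannot. We also confine almost all of the cohomology to a window centered at the middle dimension.

We first state the upper bound and compare it with the known lower bounds. Next we explain what it implies about the location of the cohomology. We end the introduction with the graph complex behind both results and its relation to earlier work.

\subsection{The cohomology in high degrees}

The group $H^{4g-5}(\cM_g;\Q)$ is zero, by work of Church, Farb and Putman \cite{CFP12} and of Morita, Sakasai and Suzuki \cite{MSS}. In \cite{CFP14}, Church, Farb and Putman conjectured that for fixed $k$ the group $H^{4g-5-k}(\cM_g;\Q)$ also vanishes once $g$ is large. In \cite{CGP}, Chan, Galatius and Payne disprove this. They show that $\dim H^{4g-6}(\cM_g;\Q)$ eventually exceeds $\beta^g$ for every $1<\beta<1.3247\ldots$, the real root of $x^3-x-1$. In \cite{PW}, Payne and Willwacher show that $\dim H^{4g-6-j}(\cM_g;\Q)$ grows at least exponentially for all $0\leq j\leq53$, except possibly $j=1,4,7,20,51$.

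These results are proved one Hodge weight at a time, so they give no upper bound for the whole group. Counting cells in the fat graph decomposition gives only a bound of the form $C^gg^{2g}$, even in the top degree. To our knowledge no exponential upper bound has been given for any $k\geq1$. We prove the following, where $\cM_{g,n}$ is the moduli space of surfaces with $n$ ordered marked points.

\begin{thma}\label{thmA}
Let $k\geq0$. For $g\geq2$ we have
\[\dim H^{4g-5-k}(\cM_g;\Q)\leq2e^k(k+1)^{2g},\]
and for $g,n\geq1$ we have
\[\dim H^{4g-4+n-k}(\cM_{g,n};\Q)\leq2e^k(k+1)^{2g}(2g+n)^{n-1}.\]
The same bounds, multiplied by $\dim V$, hold with coefficients in any finite dimensional rational representation $V$ of the corresponding mapping class group.
\end{thma}

Thus the growth is exactly of exponential type in all the degrees treated in \cite{CGP,PW}. In the first of these degrees the proof gives
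\[1.32^g\leq\dim H^{4g-6}(\cM_g;\Q)\leq2\cdot4^g\qquad\text{for all large }g.\]
We do not determine the base of the exponential.

\subsection{The location of the cohomology}

Theorem \ref{thmA} is uniform in $k$, so it can be compared with \eqref{HZ} when $k$ is a small multiple of $g$. By applying it to the boundary strata of moduli space we can also control the low degrees. Let $\Mbar_g$ denote the Deligne--Mumford compactification.

\begin{thma}\label{thmB}
For every $\eta>0$ there is a $c>0$ such that for all large $g$
\[\sum_{|i-3g|\geq(1-c)g}\dim H^i(\cM_g;\Q)\leq(\eta g)^{2g}.\]
The same holds with $\Mbar_g$ in place of $\cM_g$.
\end{thma}

Take $\eta<1/9$. Then by \eqref{HZ} the degrees outside the interval from $(2+c)g$ to $(4-c)g$ carry an exponentially small proportion of the cohomology of $\cM_g$. The interval given by the theorems of Madsen--Weiss and Harer runs from $2g/3$ to $4g$. One may hope that the interval can be shrunk to $3g\pm o(g)$, but we do not prove this.

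\subsection{Admissible fat graphs and the Steinberg module}

Let $\Gamma=\Mod_g^1$ be the mapping class group of a surface of genus $g\geq1$ with one boundary component. Harer shows in \cite{Har} that $\Gamma$ is a duality group of dimension $4g-2$. Its dualizing module $\St=H^{4g-2}(\Gamma;\Z\Gamma)$ is called the \emph{Steinberg module}. We deduce Theorem \ref{thmA} from the following integral statement, in which $S(a,b)$ is a Stirling number of the second kind.

\begin{thma}\label{thmC}
The Steinberg module has a resolution
\[0\to F_{4g-2}\to\cdots\to F_1\to F_0\to\St\to0\]
by free $\Z\Gamma$-modules with
\[\operatorname{rank}F_k\leq S(2g+k+1,k+1)\leq e^k(k+1)^{2g}.\]
For every $\Gamma$-module $V$ there is an isomorphism $H^{4g-2-k}(\Gamma;V)\cong H_k(F_*\otimes_\Gamma V)$.
\end{thma}

The case $k=0$ is the theorem of Broaddus that $\St$ is cyclic \cite{Bro}. The case $k=1$ gives a presentation of $\St$ with exponentially many relations. We will see that every presentation needs exponentially many.

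The method resembles Egas Santander's comparison of fat graph models \cite{ES}. She shows that one may restrict to \emph{admissible} fat graphs, in which a part of the boundary is required to be embedded, without changing the homotopy type. She then filters these graphs using two moves: collapsing edges of the embedded part, and pushing vertices away from it. The result is Costello's smaller complex of black and white graphs \cite{Cos,WW}. We use two analogous moves on fat graphs containing an embedded boundary interval. The first move identifies our complex with Godin's model of $\Gamma$ \cite{God}. The second is applied repeatedly, in the manner of Hatcher's flow \cite{Hat}, and cancels all but a few graphs. Each surviving graph is built in $2g$ steps. The number of choices at each step is bounded by the number of vertices on the interval, and this number depends on $k$ but not on $g$.

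Two other constructions are close to ours. Cancelling a vertex against its push-off is the argument used by Lambrechts and Voli\'c for graphs without fat structure \cite{LV}. For such graphs, Willwacher's work \cite{Wil} together with \cite{CGP} embeds the dual of the top weight part of $H^{4g-6}(\cM_g;\Q)$ in the degree $g$ part of a free Lie algebra on two generators, which bounds this part by $2^g$.

Secondly, our surviving graphs are encoded by monotone sequences of transpositions. Sequences of this kind also index the complex which Ehrenfried and Visy extracted from B\"odigheimer's parallel slit model, and which has been used for calculations in low genus \cite{ABE,Vis}. We expect that complex to agree with $F_*\otimes_\Gamma\Z$, and counting its generators should give another route to Theorem \ref{thmA} with constant coefficients. We have not seen this consequence drawn, and our proofs do not use the slit model.

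Section \ref{prelim} fixes our conventions on graphs and recalls Godin's model. Section \ref{complex} introduces the complex of admissible graphs and proves Theorem \ref{thmC}. Section \ref{moduli} contains the proofs of Theorems \ref{thmA} and \ref{thmB}.

\section{Preliminary definitions}\label{prelim}

We fix $g\geq1$, a compact oriented surface $S$ of genus $g$ with one boundary component, and a point $*\in\partial S$. Then $\Gamma$ is the group of isotopy classes of orientation preserving homeomorphisms of $(S,*)$. We pass between left and right $\Gamma$-modules by inversion.

\begin{dfn}
A \emph{fat graph} is a finite connected graph with a cyclic order on the half edges at each vertex. A \emph{corner} is the gap between a half edge and its successor. A fat graph with a distinguished corner is \emph{rooted}. A fat graph $G$ thickens to an oriented surface $\Sigma_G$. The \emph{genus} of $G$ is the genus of $\Sigma_G$, and the \emph{boundary cycles} of $G$ are the components of $\partial\Sigma_G$.
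\end{dfn}

A root determines a point of $\partial\Sigma_G$ and a total order on the half edges at its vertex. A rooted fat graph has no non-trivial automorphisms. We need only the following special case of the black and white graphs of \cite{Cos,WW,ES}.

\begin{dfn}
A \emph{black and white graph} is a rooted fat graph of genus $g$ with one boundary cycle, in which every vertex other than the one containing the root has valence at least three. The vertex containing the root is \emph{white} and the others are \emph{black}. The half edges at the white vertex are called \emph{white half edges}. We write $s(G)\geq1$ for their number and $b(G)$ for the number of black vertices.
\end{dfn}

\begin{rmk}\label{euler}
By Euler's formula $G$ has $2g+b(G)$ edges. Writing $|v|$ for the valence of $v$, we get
\[s(G)+\sum_{v\text{ black}}(|v|-2)=4g.\]
In particular there are finitely many black and white graphs, and $s(G)\leq4g$.
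\end{rmk}

\begin{dfn}
A \emph{marking} of $G$ is an isotopy class of orientation preserving homeomorphisms $\Sigma_G\to S$ taking the root to $*$. An \emph{orientation} of $G$ is an ordering of its edges up to even permutations. The group $\Gamma$ acts freely and transitively on the markings of $G$.
\end{dfn}

\begin{dfn}[Collapses and blow-ups]
Let $f$ be an edge of $G$ which is not a loop. The \emph{collapse} $G/f$ is obtained by contracting $f$ to a vertex, which is white if one end of $f$ was white. It inherits a root and a marking. It is oriented by moving $f$ to the first position and deleting it. If $f$ joins the white vertex to a black vertex $v$, then the white half edge of $f$ is replaced by an interval of $|v|-1\geq2$ white half edges.

Conversely, let $I$ be an interval of at least two white half edges. The \emph{blow-up of $G$ along $I$} is obtained by moving $I$ to a new black vertex. This vertex is joined to the white vertex by a new edge, whose white half edge takes the place of $I$.
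\end{dfn}

Let $C_k$ be the abelian group generated by isomorphism classes of marked oriented black and white graphs with $s(G)=1$ and $b(G)=k+1$, where reversing the orientation changes the sign. These are the fat graphs with a single leaf. The group $C_k$ is a finitely generated free $\Z\Gamma$-module. The differential $C_k\to C_{k-1}$ is the sum of the collapses of all edges other than the loops and the leaf.

\begin{thm}[\cite{God,Har}]\label{godin}
For every $\Gamma$-module $V$ there is a natural isomorphism $H_k(C_*\otimes_\Gamma V)\cong H^{4g-2-k}(\Gamma;V)$. The complex $C_*$ is a free resolution of $\St$.
\end{thm}

\begin{rmk}
We recall how this form of the statement arises. By \cite{God}, see also \cite[Sections 3.2 and 4.2]{ES}, the marked graphs with a single leaf index the cells of a contractible CW-complex with a free $\Gamma$-action. The cell of $G$ has dimension $\sum_{v\text{ black}}(|v|-3)=4g-1-b(G)$, and the cellular coboundary collapses edges. This gives the isomorphism. The orientations used there differ from ours by $\det H_1(G;\R)$, see \cite{CV}, and this line is canonically oriented by the intersection form of $S$. The second assertion is the case $V=\Z\Gamma$ combined with Harer's duality theorem.
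\end{rmk}

\section{The chain complex of admissible graphs}\label{complex}

\subsection{The definition}

\begin{dfn}
An \emph{admissible graph} is a black and white graph $G$ together with a partition of its white half edges into non-empty consecutive intervals $I_1<I_2<\cdots<I_m$. We call these intervals the \emph{sectors} of $G$. The $m-1$ corners which separate them are the \emph{cuts}. Thus the cuts form an arbitrary subset of the $s(G)-1$ corners at the white vertex other than the root.
\end{dfn}

\begin{rmk}
Expand the white vertex to an interval with $m$ vertices, and attach the sector $I_j$ to the $j$-th vertex, always on the same side. The result is a fat graph with an embedded boundary interval. This is the analogue for an interval of the admissible cycles in \cite{ES}. Deleting a cut collapses an edge of the interval, and blowing up a sector pushes a vertex away from the interval.
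\end{rmk}

\begin{dfn}
Let $X_{b,m}$ be the free $\Z\Gamma$-module spanned by marked oriented admissible graphs with $b$ black vertices and $m$ sectors, with the same sign convention as before. We define $d\colon X_{b,m}\to X_{b-1,m}$ and $\delta\colon X_{b,m}\to X_{b,m-1}$ by
\[dG=\sum_{f\text{ not a loop}}G/f,\qquad\delta G=\sum_{j=1}^{m-1}(-1)^j\,(G\text{ with its }j\text{-th cut deleted}).\]
Here $G/f$ has the same cuts as $G$. In other words, if a white half edge is replaced by an interval, then this interval belongs to the sector of that half edge.

Both maps square to zero, and they commute. The \emph{chain complex of admissible graphs} $X_*$ is the total complex, with $X_{b,m}$ in degree $b+m-2$ and with differential $d+(-1)^b\delta$. It is bounded by Remark \ref{euler}.
\end{dfn}

\subsection{Admissible graphs as a model for the Steinberg module}

We compute the homology of $X_*$ by taking the two differentials in either order. Theorem \ref{thmC} follows from the next statement and Theorem \ref{godin}.

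\begin{thm}\label{main}
Let $F_k=X_{0,k+2}/dX_{1,k+2}$, with the differential induced by $\delta$. Then $F_*$ is a complex of free $\Z\Gamma$-modules which is chain homotopy equivalent to $C_*$. It is concentrated in degrees $0\leq k\leq4g-2$, and
\[\operatorname{rank}F_k\leq S(2g+k+1,k+1)\leq e^k(k+1)^{2g}.\]
\end{thm}

\begin{proof}
Proposition \ref{forget} below gives a quasi-isomorphism $X_*\to C_*$. By Proposition \ref{rows}, each row $(X_{*,m},d)$ has homology only at $b=0$, and this homology is free. Hence the projection $X_*\to F_*$ is a quasi-isomorphism as well. All three complexes are bounded and free, so both maps are chain homotopy equivalences.

The first bound on the rank and the vanishing of $F_{-1}$ are Proposition \ref{count}. We have $F_k=0$ for $k>4g-2$ because $m\leq s(G)\leq4g$. Finally, $S(2g+N,N)\leq N^{2g+N}/N!$ and $N^N/N!\leq e^{N-1}$, and we take $N=k+1$.
\end{proof}

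\subsubsection{Collapsing the interval}

\begin{prop}\label{forget}
The graphs with $s(G)\geq2$ span an acyclic subcomplex of $X_*$, and the quotient is $C_*$.
\end{prop}

\begin{proof}
Deleting a cut or collapsing an edge between black vertices does not change $s(G)$. Collapsing an edge at the white vertex increases it. So these graphs span a subcomplex. A graph with $s(G)=1$ has one sector and degree $b(G)-1$, and the collapse of its leaf is zero in the quotient. Thus the quotient is $C_*$.

Filter the subcomplex by the number of black vertices. The associated graded complex has differential $\pm\delta$. It is a direct sum with one summand for each marked black and white graph $G$ with $s(G)\geq2$. The summand of $G$ is spanned by all subsets of a set of $s(G)-1\geq1$ corners. It is the augmented chain complex of a simplex, which is acyclic.
\end{proof}

\subsubsection{The filtration}

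We now fix $m$ and study the differential $d$. We would like to cancel each graph against its blow-up along the last sector. This is impossible when that sector is a single half edge of a loop. In this case we remove the loop and try again.

\begin{cons}\label{procedure}
Let $G$ be an admissible graph. We describe a procedure whose state is a list $(I_1,\dots,I_r)$ of disjoint, possibly empty, intervals of white half edges. The intervals need not be listed in increasing order. At every stage, the white half edges outside these intervals will be paired with each other to form loops.

The initial state is the list of sectors. If $r=0$ we stop and call $G$ \emph{terminal}. Otherwise we call $I_r$ the \emph{active} interval, and exactly one of the following cases occurs.
\begin{itemize}
\item[$(i)$] $I_r$ is empty. We remove it from the list and continue.
\item[$(ii)$] $I_r=\{h\}$, where $h$ belongs to a loop $\{h,\bar h\}$. Then $\bar h$ lies in $I_a$ for some $a<r$. Write $I_a=(L,\bar h,R)$. We replace $I_a$ by $L$ and $I_r$ by $R$, and continue.
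\item[$(iii)$] $I_r=\{h\}$, where the edge of $h$ ends at a black vertex. We stop, call $G$ \emph{collapsible}, and call this edge \emph{distinguished}.
\item[$(iv)$] $I_r$ has at least two elements. We stop and call $G$ \emph{expandable}.
\end{itemize}
Each step of type $(i)$ or $(ii)$ removes an interval or two half edges, so the procedure stops. The \emph{history} of $G$ is the sequence of steps of types $(i)$ and $(ii)$ which were performed, where for each step of type $(ii)$ we record the pair $(a,r)$.
\end{cons}

Note that a step of type $(ii)$ uses up one interval and splits another into two. So the list never has more than $m$ entries. This is the source of the exponential bound.

\begin{lem}\label{history}
Let $G$ be an admissible graph.
\begin{itemize}
\item[$(a)$] If $f$ is not a loop, then the history of $G$ is an initial segment of the history of $G/f$. At the end of this segment, the state of $G/f$ is the final state of $G$, with the white half edge of $f$, if there is one, replaced by the corresponding interval.
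\item[$(b)$] Collapsing the distinguished edge is a bijection from the marked collapsible graphs with a given history to the marked expandable graphs with that history.
\end{itemize}
\end{lem}

\begin{proof}
In a step of type $(i)$ or $(ii)$, the active interval is empty or consists of a half edge of a loop. Hence neither the active interval nor the half edges which are removed meet $f$. Collapsing $f$ replaces at most one white half edge by an interval, and loops remain loops. So, by induction on the number of steps, the procedure for $G/f$ performs the same steps with the same pairs $(a,r)$. This proves $(a)$.

If $f$ is the distinguished edge, then at the end of this segment the active interval of $G/f$ has at least two elements. So $G/f$ is expandable and has the same history as $G$.

Conversely, let $G'$ be expandable, with final active interval $I$. At each earlier stage $I$ is contained in a single interval of the list, since intervals are only ever subdivided. That interval is not active, because the procedure did not stop. Now let $G$ be the blow-up of $G'$ along $I$. The loops which were removed are disjoint from $I$, so they are still loops in $G$. The same induction shows that the procedure for $G$ performs the same steps as for $G'$. Its active interval is then the white half edge of the new edge. So $G$ is collapsible, and the new edge is distinguished. The two constructions are inverse to each other, which proves $(b)$.
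\end{proof}

\begin{prop}\label{rows}
The homology of $(X_{*,m},d)$ is concentrated at $b=0$. There it is a free $\Z\Gamma$-module, with one generator for each unmarked terminal graph with $m$ sectors.
\end{prop}

\begin{proof}
In a terminal graph every white half edge belongs to a loop. Since the graph is connected, it has no black vertices. So the terminal graphs span a free submodule $T\subset X_{0,m}$, which is a subcomplex. We show that $X_{*,m}/T$ is acyclic.

By Lemma \ref{history}$(a)$, the graphs whose history has length at least $p$ span a subcomplex. This defines a finite filtration of $X_{*,m}/T$. The associated graded complex is a direct sum over histories $w$. The summand of $w$ is $A_w\oplus B_w$, where $A_w$ is spanned by the collapsible graphs with history $w$ and $B_w$ by the expandable ones. Its differential consists of the collapses which do not change the history.

A collapse of a graph in $B_w$ lies in $B_w$, since the final active interval can only grow. Now let $G$ be a graph in $A_w$, with final active interval $\{h\}$, and let $f$ be an edge which is neither a loop nor distinguished. After the steps $w$, the active interval of $G/f$ is still $\{h\}$. Either the edge of $h$ still ends at a black vertex, and then $G/f$ lies in $A_w$. Or it has become a loop, and then $G/f$ has a longer history.

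It follows that $B_w$ is a subcomplex, and that the component $A_w\to B_w$ of the differential is the collapse of the distinguished edge. By Lemma \ref{history}$(b)$ this component is an isomorphism. So $A_w\oplus B_w$ is the mapping cone of an isomorphism, and is acyclic.
\end{proof}

\subsubsection{The terminal graphs}

\begin{prop}\label{count}
There are no terminal graphs with one sector. For $m\geq2$ there are at most $S(2g+m-1,m-1)$ unmarked terminal graphs with $m$ sectors.
\end{prop}

\begin{proof}
A terminal graph can be rebuilt from its history, starting from the empty list. To undo a step of type $(i)$ we append an empty interval. To undo a step of type $(ii)$ we create a loop $\{h,\bar h\}$, replace $I_a$ by the concatenation $(I_a,\bar h,I_r)$, and replace $I_r$ by $\{h\}$. When all steps are undone we have recovered the sectors and the pairing of their half edges, and these determine the graph.

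By Remark \ref{euler} a terminal graph has $2g$ edges. So its history has $2g$ steps of type $(ii)$. Their pairs $(a_1,r_1),\dots,(a_{2g},r_{2g})$ satisfy
\[m\geq r_1\geq r_2\geq\cdots\geq r_{2g}\qquad\text{and}\qquad1\leq a_j<r_j.\]
They determine the history, since the steps of type $(i)$ are exactly those at which $r$ drops. For $m=1$ there are no such sequences. For $m\geq2$ their number is the coefficient of $x^{2g}$ in
\[\prod_{j=1}^{m-1}\frac1{1-jx}=\sum_{p\geq0}S(p+m-1,m-1)\,x^p.\qedhere\]
\end{proof}

\begin{rmk}
For $g=1$ there is a single black and white graph without black vertices. It has four white half edges, and it is terminal exactly when its last sector is a single half edge. So the ranks of $F_0$, $F_1$ and $F_2$ are $1$, $2$ and $1$. These are the numbers of cells in the presentation complex of $\Mod_1^1=\langle a,b\mid aba=bab\rangle$.
\end{rmk}

\section{The cohomology of moduli space}\label{moduli}

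In this section cohomology has rational coefficients unless others are indicated. We write $\Mod_g$ and $\Mod_{g,n}$ for the orbifold fundamental groups of $\cM_g$ and $\cM_{g,n}$. These groups and spaces have the same cohomology. The exact sequences relating the groups can be found in \cite{FM}.

\subsection{The high degrees}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\rho_k$ be the rank of $F_k$, so that $\rho_k=0$ for $k<0$. By Theorem \ref{thmC} we have $\dim H^{4g-2-k}(\Gamma;V)\leq\rho_k\dim V$ for every integer $k$.

We start with $n=1$. The group $\Gamma$ is a central extension of $\Mod_{g,1}$ by $\Z$. For a representation $V$ of $\Mod_{g,1}$ we therefore have the Gysin sequence
\begin{equation}\label{gysin}
H^{i+1}(\Gamma;V)\to H^i(\Mod_{g,1};V)\to H^{i+2}(\Mod_{g,1};V).
\end{equation}
The last group vanishes for large $i$. By descending induction on $i$ we see that $H^i(\Mod_{g,1};V)=0$ for $i>4g-3$, and that for $k\geq0$
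\begin{equation}\label{onepoint}
\dim H^{4g-3-k}(\Mod_{g,1};V)\leq(\rho_k+\rho_{k-2}+\cdots)\dim V\leq2e^k(k+1)^{2g}\dim V.
\end{equation}

Next let $g\geq2$. Let $\pi\colon\Mod_{g,1}\to\Mod_g$ be the projection, and let $\psi$ be the Euler class of the vertical cotangent bundle. Integration along the fiber gives $\pi_!(\psi\cup\pi^*x)=(2g-2)x$. So $H^i(\Mod_g;V)$ injects into $H^{i+2}(\Mod_{g,1};V)$, and the bound for $\cM_g$ follows from \eqref{onepoint}.

Finally let $n\geq2$. The kernel $\Phi$ of $\Mod_{g,n}\to\Mod_{g,n-1}$ is free of rank $2g+n-2$. Put $q=4g-4+(n-1)$. The Hochschild--Serre spectral sequence bounds $\dim H^{q+1-k}(\Mod_{g,n};V)$ by
\[\dim H^{q-k}\big(\Mod_{g,n-1};H^1(\Phi;V)\big)+\dim H^{q-(k-1)}\big(\Mod_{g,n-1};H^0(\Phi;V)\big).\]
The two coefficient modules have total dimension at most $(2g+n-1)\dim V$, and our bound increases with $k$. The result follows by induction on $n$, as does the vanishing for $k<0$.
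\end{proof}

\begin{cor}
For all large $g$ we have $1.32^g\leq\dim H^{4g-6}(\cM_g)\leq2\cdot4^g$. The same bounds hold for the least number of relations in a presentation of the $\Z\Gamma$-module $\St$.
\end{cor}

\begin{proof}
Let $R$ be this number. We claim that
\[\dim H^{4g-6}(\cM_g)\leq\dim H^{4g-4}(\cM_{g,1})\leq\dim H^{4g-3}(\Gamma)\leq R\leq\rho_1<2\cdot4^g.\]
The first inequality was shown above, and the second follows from \eqref{gysin}. The third holds because $H^{4g-3}(\Gamma)\cong\operatorname{Tor}_1^{\Z\Gamma}(\St,\Q)$. The last two follow from Theorem \ref{thmC}, as $S(2g+2,2)=2^{2g+1}-1$. The lower bound $1.32^g$ for the left hand side is the theorem of \cite{CGP} recalled in the introduction.
\end{proof}

\subsection{The low degrees}

Let $g\geq2$. We will bound the low degree cohomology of $\cM_g$ by the compactly supported cohomology of the strata of a compactification. For strata with few nodes we use Theorem \ref{thmA} and Poincar\'e duality. For strata with many nodes we count fat graphs. We refer to \cite{ACG} for the following description of the strata.

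\begin{notation}
Let $D$ be the dual graph of a stable curve of genus $g$. We write $\ell(D)$ for its number of edges. A vertex $v$ has genus $h_v$ and valence $n_v$. The numbers $2h_v-2+n_v$ are positive and their sum is $2g-2$. In particular $2h_v+n_v\leq2g$, and $D$ has at most $2g-2$ vertices and $3g-3$ edges. The stratum of $\Mbar_g$ indexed by $D$ is the quotient of $\prod_v\cM_{h_v,n_v}$ by $\Aut(D)$.

Let $\Mhat_g$ be the real oriented blow-up of $\Mbar_g$ along its boundary. It is a compact orbifold with corners, with interior $\cM_g$. Its stratum over that of $D$ is $\Mhat_D=P_D/\Aut(D)$, where $P_D$ is a principal $(S^1)^{\ell(D)}$-bundle over $\prod_v\cM_{h_v,n_v}$. The long exact sequences in compactly supported cohomology give
\begin{equation}\label{strata}
\dim H^i(\cM_g)=\dim H^i(\Mhat_g)\leq\sum_D\dim H^i_c(\Mhat_D).
\end{equation}
\end{notation}

\subsubsection{Strata with few nodes}

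\begin{prop}\label{few}
Let $\ell\geq1$ and $j\geq0$ be integers, and put $K=j+\ell+3$. Then
\[\sum_{\ell(D)=\ell}\ \sum_{i\leq2g+j}\dim H_c^i(\Mhat_D)\leq\big(24g^3(K+1)\big)^{2\ell}\,e^K(K+1)^{2g}.\]
\end{prop}

\begin{proof}
Fix $D$ with $\ell$ edges. It has at most $\ell+1\leq2\ell$ vertices. Put $a_v=2h_v-2+n_v$ if $h_v\geq1$, and $a_v=n_v-3$ if $h_v=0$. We claim that $H_c^{a_v+k}(\cM_{h_v,n_v})$ vanishes for $k<0$, and that for $k\geq0$
\[\dim H_c^{a_v+k}(\cM_{h_v,n_v})\leq2e^k(k+1)^{2h_v}(2g)^{n_v}.\]
If $h_v\geq1$, this group is dual to $H^{4h_v-4+n_v-k}(\cM_{h_v,n_v})$, and the claim follows from Theorem \ref{thmA} and its proof. If $h_v=0$, it holds because $\cM_{0,n}$ is smooth and affine of dimension $n-3$, with total Betti number $(n-1)!/2$.

We have $\sum_va_v\geq2g-3-\ell$. So a K\"unneth summand of degree $\sum_v(a_v+k_v)\leq2g+j$ satisfies $\sum_vk_v\leq K$. There are at most $(K+1)^{2\ell}$ such summands. Since $\sum_vh_v\leq g$ and $\sum_vn_v=2\ell$, each has dimension at most $(4g)^{2\ell}e^K(K+1)^{2g}$. By the Leray spectral sequence, passing to $P_D$ multiplies the bound by at most $2^\ell$. Taking $\Aut(D)$-invariants does not increase it. Hence
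\[\sum_{i\leq2g+j}\dim H_c^i(\Mhat_D)\leq\big(6g(K+1)\big)^{2\ell}e^K(K+1)^{2g}.\]
The graph $D$ is determined by the endpoints of its edges and the genera of its vertices. So there are at most $(2g)^{4\ell}$ choices for it.
\end{proof}

\subsubsection{Strata with many nodes}

We begin with a standard estimate.

\begin{lem}\label{maps}
There are at most $81^E(4h)^{2h}$ rooted fat graphs of genus $h$ with $E$ edges, where $0^0=1$.
\end{lem}

\begin{proof}
Choose a spanning tree $T$ of such a graph $G$ and walk around it, starting at the root. For each half edge, record whether it is the first passage along an edge of $T$, the second such passage, or not in $T$. This gives a word of length $2E$ in three letters. The word and the rooted graph $G/T$ together determine $G$.

The dual of $G/T$ has one boundary cycle, and we apply the same step to it. We are left with a rooted fat graph of genus $h$ with one vertex and one boundary cycle. It has $2h$ edges, so there are at most $(4h-1)!!\leq(4h)^{2h}$ choices for it.
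\end{proof}

\begin{prop}\label{many}
There is an absolute constant $C$ with the following property. For every $N>0$ and all sufficiently large $g$,
\[\sum_{\ell(D)>Ng/\log g}\ \sum_i\dim H_c^i(\Mhat_D)\leq C^ge^{-Ng/5}g^{2g}.\]
\end{prop}

\begin{proof}
By Strebel's theorem \cite[Section 2]{Kon}, for $n\geq1$ the space $\cM_{h,n}\times\R_{>0}^n$ is a union of open orbicells. These are indexed by the fat graphs of genus $h$ with $n$ ordered boundary cycles and all vertices at least trivalent. The decomposition is compatible with permuting the marked points.

Let $\ell=\ell(D)$. It follows that $P_D\times\R_{>0}^{2\ell}$ is stratified by finite quotients of spaces $\R^a\times(S^1)^\ell$, and that $\Aut(D)$ permutes the strata. Up to a shift, $H_c^*(\Mhat_D)$ is the part of $H_c^*(P_D\times\R_{>0}^{2\ell})$ on which $\Aut(D)$ acts by the orientation character of $\R_{>0}^{2\ell}$. So its dimension is at most $2^\ell\leq8^g$ times the number of orbits of strata. An orbit is the isomorphism class of a collection of fat graphs $(G_v)$, together with a pairing of all their boundary cycles whose dual graph is $D$. The graphs $G_v$ have at most $6g-6$ edges in total.

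We count the collections for which $D$ has first Betti number $\beta$ and has $t$ vertices of positive genus. Choose a spanning tree of $D$ with a base vertex. Root the graph at the base vertex arbitrarily. Root every other $G_v$ on the boundary cycle which leads towards the base vertex. Fix once and for all an order on the boundary cycles of each rooted fat graph, and use it to list the $G_v$ in depth first order. The collection is then determined by the following data.
\begin{itemize}
\item[-] The sequence of the numbers of edges of the $G_v$ and the sequence of their genera. There are at most $2^{6g}\cdot2^{3g}$ choices.
\item[-] The rooted graphs $G_v$. By Lemma \ref{maps} there are at most $81^{6g}\prod_v(4h_v)^{2h_v}$ choices.
\item[-] The set of boundary cycles which lead away from the base vertex in the spanning tree. There are at most $2^{6g}$ choices.
\item[-] The pairing of the $2\beta$ boundary cycles not used by the spanning tree. There are at most $(2g)^\beta$ choices.
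\end{itemize}
We have $\sum_vh_v=g-\beta$. The inequality of arithmetic and geometric means gives
\[\prod_vh_v^{2h_v}\leq g^{2(g-\beta)}\prod_{h_v\geq1}(h_v/g)^2\leq g^{2(g-\beta)}t^{-2t}.\]
So there are at most $C_0^g\,g^{2g}\,g^{-\beta}t^{-2t}$ collections, for an absolute constant $C_0$.

The graph $D$ has $\ell+1-\beta-t$ vertices of genus zero, and they are at least trivalent. Hence $2\ell\geq3(\ell+1-\beta-t)+t$, so that $\ell\leq3\beta+2t$. Thus one of $\beta$ and $t$ exceeds $Ng/(5\log g)$. If it is $\beta$, then $g^\beta\geq e^{Ng/5}$. If it is $t$, then $t^2\geq g$ for large $g$, and $t^{2t}\geq g^t\geq e^{Ng/5}$. We finish by summing over the at most $(g+1)^2$ pairs $(\beta,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $C$ be the constant of Proposition \ref{many}. Choose $N$ such that $Ce^{-N/5}\leq\eta^2/2$. Then choose $0<c<1/2$ such that $4c^2e^{9N+1}\leq\eta^2/2$. Put
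\[L=Ng/\log g\qquad\text{and}\qquad U=2^{-g}(\eta g)^{2g}.\]
We assume throughout that $g$ is large.

By Theorem \ref{thmA},
\begin{equation}\label{top}
\sum_{i\geq(4-c)g-6}\dim H^i(\cM_g)\leq\sum_{0\leq k\leq cg+1}2e^k(k+1)^{2g}\leq e^g(2cg)^{2g}\leq U.
\end{equation}
This accounts for the high degrees.

For the degrees $i\leq(2+c)g$ we use \eqref{strata}. The stratum with $\ell(D)=0$ is $\cM_g$. By Poincar\'e duality and \eqref{top} it contributes at most $U$. The strata with $\ell(D)>L$ contribute at most $U$ in total, by Proposition \ref{many}. For $1\leq\ell\leq L$ we apply Proposition \ref{few} with $j=\lfloor cg\rfloor$. Then $K+1\leq2cg\leq g$, so the strata with $\ell$ nodes contribute at most
\[(24g^4)^{2L}e^g(2cg)^{2g}\leq g^{9L}e^g(2cg)^{2g}=e^{(9N+1)g}(2cg)^{2g}\leq U.\]
The sum in the theorem is therefore at most $(L+3)U\leq(\eta g)^{2g}$.

Both propositions hold for the strata of $\Mbar_g$ as well, by the same proofs with the torus bundles omitted. So the degrees $i\leq(2+c)g$ of $H^*(\Mbar_g)$ contribute at most $(L+2)U$. By Poincar\'e duality on $\Mbar_g$, so do the degrees $i\geq(4-c)g$. Since $2(L+2)U\leq(\eta g)^{2g}$, the proof is complete.
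\end{proof}

\end{document}
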